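# Strong quasipositivity at minimal braid index, and a counterexample to the transverse Bennequin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every strongly quasipositive link is the closure of a strongly quasipositive braid with the minimal number of strands. We also construct transverse knots in the standard contact 3-sphere that attain Bennequin's bound but are not transversely isotopic to the closure of any strongly quasipositive braid. The first result, together with a recent theorem of Iida and Suzuki, proves the minimal-index form of the Bennequin sharpness conjecture. The second disproves its transverse form. Both rest on one structure theorem: a closed braid bounds a Legendrian ribbon if and only if conjugations and exchange moves make the braid strongly quasipositive.

## 1. Introduction

A basic problem about Legendrian and transverse links is to understand when the upper bounds on their classical invariants are attained. Ng [Ng] showed that the Kauffman bound is attained for two-bridge links. This paper concerns the first such bound, due to Bennequin [Ben]:

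$$sl(T)\le -\chi(L).$$

Here $T$ is a transverse link of oriented link type $L$ in the standard contact $S^3$, and $\chi(L)$ is the largest Euler characteristic of a Seifert surface. Seifert surfaces may be disconnected but have no closed components. We call $T$ *sharp* if equality holds.

The closure $\hat\beta$ of an $n$-braid $\beta$ with exponent sum $w(\beta)$ is a transverse link with $sl=w(\beta)-n$. The *band generators* of $B_n$ are

$$a_{ij}=a_{ji}=(\sigma_{j-1}\cdots\sigma_{i+1})\,\sigma_i\,(\sigma_{j-1}\cdots\sigma_{i+1})^{-1},\qquad i<j.$$

A word in the $a_{ij}^{\pm1}$ determines a *Bennequin surface*, with $n$ discs and one band for each letter. A braid is *strongly quasipositive* (SQP) if it is a positive word in the $a_{ij}$. A surface is *quasipositive* if it is isotopic to the Bennequin surface of such a word. A link type is SQP if it contains the closure of an SQP braid. We write $b(L)$ for the braid index.

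### Previous results

Closures of SQP braids are sharp. The converse has been conjectured in three forms.

* **Topological form.** A link type with a sharp representative is SQP.
* **Minimal form.** Such a link type is the closure of an SQP braid on $b(L)$ strands. See the stronger form of Conjecture 2 in Ito–Kawamuro [IK], and Hamer–Ito–Kawamuro [HIK, Conjecture 2.1].
* **Transverse form.** Every sharp transverse link is transversely isotopic to the closure of an SQP braid. This is the defect-zero case of [IK, Conjecture 1]. See also Hayden [Ha2, Conjecture 4.1].

Iida and Suzuki [IS] recently proved the topological form. They showed moreover that every Seifert surface of maximal Euler characteristic for such a link is quasipositive, up to smooth isotopy.

The minimal form was known for links of braid index three [BM, IK], and for strongly homogeneous links and knots with at most twelve crossings [HIK]. Hayden [Ha1] proved that a quasipositive link has a quasipositive minimal braid. That result allows arbitrary conjugates of the $\sigma_i$, so it gives no embedded surface. Two neighbouring statements are false: a positive braid knot need not have a positive minimal braid [St], and a knot need not have a minimal genus Bennequin surface on $b(L)$ strands [HS].

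The transverse form was known for closed 3-braids [BM, IK] and for fibered links [EV].

### New results

**Theorem 1.** *Every quasipositive surface $F$ is isotopic to the Bennequin surface of a positive band word on $b(\partial F)$ strands. In particular, every SQP link is the closure of an SQP braid of minimal index.*

Combining this with [IS] gives the following corollary. It is the only place where we use [IS].

**Corollary.** *The minimal form is true. If $L$ has a sharp representative, then every Seifert surface of maximal Euler characteristic for $L$ is isotopic to a Bennequin surface with $b(L)$ discs and $b(L)-\chi(L)$ positive bands.*

For the second result, work in $B_6$. Put $x=a_{26}a_{24}a_{26}^{-1}$ and $x'=a_{35}a_{15}a_{35}^{-1}$. For $N\ge1$, let $p=2N+1$ and $q=2N$, and define

$$\beta_N=\big(a_{36}^{p}\,a_{35}^{p}\,a_{24}^{p}\,a_{14}^{p}\,x^{p}\,a_{25}\big)\big(a_{36}^{q}\,a_{26}^{q}\,a_{15}^{q}\,a_{14}^{q}\,x'^{\,q}\,a_{25}\big).\tag{1}$$

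**Theorem 2.** *The closure $\hat\beta_N$ is a sharp transverse knot of genus $10N+1$. For all sufficiently large $N$, it is not transversely isotopic to the closure of any SQP braid, on any number of strands, nor to the boundary of any Legendrian ribbon. Hence the transverse form is false.*

A *Legendrian ribbon* is the surface obtained by thickening a Legendrian graph along the contact planes. Its boundary is transverse. An *exchange move* replaces $P\sigma_{n-1}^{\pm1}Q\sigma_{n-1}^{\mp1}$ by $P\sigma_{n-1}^{\mp1}Q\sigma_{n-1}^{\pm1}$, where $P,Q\in B_{n-1}$. Two braids are *exchange equivalent* if they differ by conjugations and exchange moves. This relation preserves the number of strands, the exponent sum, and the transverse type [BW].

**Theorem 3.** *Suppose $\hat\beta$ is transversely isotopic to the boundary of a Legendrian ribbon $F$. Then $\beta$ is exchange equivalent to a positive band word whose Bennequin surface is isotopic to $F$.*

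The converse holds by (Q1) below. Theorem 3 is a counterpart, for embedded surfaces, of Orevkov's theorem that quasipositivity is invariant under positive Markov moves [Or].

Our main tool is the theory of Dynnikov and Prasolov, which studies a surface with respect to the standard contact structure and its mirror image at once. The key observation is that the mirror dividing set of a quasipositive surface must cut it into discs. This lets us arrange the two dividing sets so that the braid axis meets the surface only positively. For Theorem 2, we show that $\beta_N$ admits no exchange move and has no SQP conjugate.

## 2. Quoted results

### 2.1 Quasipositive surfaces

Write $\overline{tb}(K)$ for the maximal Thurston–Bennequin number of a knot type $K$, and $K^*$ for its mirror image.

**(Q1)** A Legendrian ribbon $F$ is quasipositive, and $sl(\partial F)=-\chi(F)$. Conversely, the Bennequin surface of a positive band word $\beta$ is isotopic to a Legendrian ribbon whose boundary is transversely isotopic to $\hat\beta$ [BI, Ha2].

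**(Q2)** Let $c$ be a non-contractible simple closed curve on a quasipositive surface, with surface framing $f$. Then $\overline{tb}(c)\ge f$. Indeed, an annular neighbourhood of $c$ is quasipositive [Ru1], and this is equivalent to the inequality [Ru2].

**(Q3)** For every knot, $\overline{tb}(K)+\overline{tb}(K^*)\le-2$. This follows by adding the Kauffman bounds for $K$ and $K^*$; see [Ng].

**(Q4)** Suppose a Seifert surface of maximal Euler characteristic for a closed $n$-braid meets the axis transversely and only positively. Then it is isotopic to the Bennequin surface of a band word for a conjugate of that braid [Ben, BM, BF]. This is the basic case of braid foliation theory: after closed leaves are removed, every regular leaf joins the axis to the boundary, and every saddle is a band.

### 2.2 Grid links

On $S^3\subset\mathbb C^2$, put $\theta=\arg z_1$ and $\varphi=\arg z_2$, and define

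$$\alpha_\pm=|z_2|^2d\varphi\pm|z_1|^2d\theta,\qquad \xi_\pm=\ker\alpha_\pm .$$

Thus $\xi_+$ is the standard contact structure and $\xi_-$ is its mirror image. The braid axis is $A=\{z_1=0\}$, and we put $A'=\{z_2=0\}$. Note that

$$\alpha_+=\alpha_-\ \text{ along }A,\qquad \alpha_+=-\alpha_-\ \text{ along }A'.\tag{2}$$

A *join arc* runs from $A$ to $A'$ with $\theta$ and $\varphi$ constant. It is Legendrian for both structures. A *grid link* is an oriented link made of join arcs. It is encoded by a toroidal grid diagram, also called a rectangular diagram.

A grid link $R$ determines a closed braid $\beta(R)$. At each vertex on $A$, push $R$ off the axis so that it passes from the incoming arc to the outgoing arc with $\theta$ increasing. Then perturb the remaining arcs.

**(G1)** Every closed braid is isotopic, as a closed braid, to some $\beta(R)$. As a transverse link, $\beta(R)$ is the positive push-off of the $\xi_+$-Legendrian link $R$ [KN, NT].

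**(G2)** Commutations of the grid preserve the exchange class of $\beta(R)$. So do two of the four types of grid stabilization, which can be applied to any component. One of these is a negative stabilization for $\xi_+$ and preserves the $\xi_-$-Legendrian type. The other is a stabilization for $\xi_-$ and preserves the $\xi_+$-Legendrian type [NT].

**(G3)** Given a $\xi_+$-Legendrian type and a $\xi_-$-Legendrian type of the same oriented link, some grid link represents both [DP1, Theorem 7].

### 2.3 Tiled surfaces

By a *tiled surface* we mean the surface associated with a rectangular diagram of a surface [DP2, DP3]. We use only oriented ones without closed components, and only the following properties.

A tiled surface $F$ is divided into quadrilaterals whose sides are join arcs. Its boundary is a grid link. It meets $A\cup A'$ exactly at the vertices, where it is tangent to both $\xi_+$ and $\xi_-$.

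The surface is convex for both structures, with dividing sets $\Gamma_+$ and $\Gamma_-$. In each tile, $\Gamma_+$ joins the midpoints of two opposite sides, and $\Gamma_-$ joins the midpoints of the other two. So each component of $F\setminus(\Gamma_+\cup\Gamma_-)$ contains exactly one vertex.

A component of $F\setminus\Gamma_\pm$ is *$\xi_\pm$-positive* or *$\xi_\pm$-negative* according to the sign of $\alpha_\pm$ on a contact vector field that coorients $F$. Dynnikov and Prasolov record these signs by orienting $\Gamma_\pm$. All maps and isotopies of dividing sets below preserve the signs. By (2):

**(T0)** A vertex is a negative intersection point of $F$ with $A$ if and only if it is both $\xi_+$-negative and $\xi_-$-negative.

For a component $K$ of a grid link, let $-m_\pm(K)$ be its Thurston–Bennequin number for $\xi_\pm$, relative to the framing induced by a Seifert surface of the whole link. For $\xi_-$ this is computed in the mirror image. If the link bounds a tiled Seifert surface, then $\Gamma_\pm$ has $2m_\pm(K)$ endpoints on $K$.

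**(T1) Representability** ([DP2, §4] and [DP3, Theorem 2.1]). Let $F$ be a $\xi_+$-convex Seifert surface with Legendrian boundary. Let $R$ be a grid link that is $\xi_+$-Legendrian isotopic to $\partial F$, with $m_-\ge0$ on every component. Then an orientation-preserving homeomorphism of $S^3$ takes $F$ to a tiled surface bounded by $R$, and takes the dividing set of $F$ to $\Gamma_+$.

A pair of dividing sets on $F$ is *admissible* if:

* they are transverse and do not meet on $\partial F$;
* every component of each meets the other;
* every component of the complement of their union is contractible, and its intersection with $\partial F$ is empty or contractible.

**(T2) Repositioning** ([DP3, Theorem 2.2], with the two given realizations equal). Let $F$ be a tiled surface bounded by $R$. Let $(\Gamma'_+,\Gamma'_-)$ be an admissible pair with $\Gamma'_\pm$ isotopic to $\Gamma_\pm$ in $F$. The two isotopies are independent, and endpoints may slide along $\partial F$. Then an orientation-preserving homeomorphism of $S^3$ takes $(F,\Gamma'_+,\Gamma'_-)$ to a tiled surface with its two dividing sets, whose boundary is obtained from $R$ by commutations.

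Commutations are called exchange moves in [DP3]. We reserve that term for braids.

## 3. Proof of Theorem 3

A *half-disc* in a surface is a disc that meets the boundary of the surface in one arc.

**Lemma 4.** *Let $F$ be a Legendrian ribbon. Let $\Lambda$ be a Legendrian link whose positive push-off is transversely isotopic to $\partial F$. After sufficiently many negative stabilizations of each component, $\Lambda$ bounds a convex surface isotopic to $F$ whose negative region is a union of disjoint half-discs.*

*Proof.* Let $\Sigma$ be the convex boundary of a standard neighbourhood of the underlying Legendrian graph. Its positive region is isotopic to $F$, and its dividing set is transversely isotopic to $\partial F$.

Near a dividing curve, choose coordinates $(x,y,t)$ with $x\in\mathbb R/\mathbb Z$ such that the contact form is $dx-y\,dt$, the surface is $\{t=0\}$, and the positive region is $\{y<0\}$. Take a large integer $m$, and define $\varepsilon$ by $\pi m\varepsilon^2=1$. For $0\le\lambda\le1$, consider the closed curves

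$$x=\varepsilon^2\Big(\lambda^2\!\int_0^s\cos^2u\,du+(1-\lambda^2)\frac s2\Big),\qquad y=\lambda\varepsilon\cos s,\qquad t=\lambda\varepsilon\sin s,$$

where $s\in\mathbb R/2\pi m\mathbb Z$. They are embedded, and the contact form takes the value $(1-\lambda^2)\varepsilon^2/2$ on their tangent vectors. So the curve with $\lambda=1$ is Legendrian. Its positive push-off is transversely isotopic to the dividing curve, which is the curve with $\lambda=0$.

The Legendrian curve projects to an embedded curve in the $(x,y)$-annulus. It therefore lies on a graph over $\Sigma$, and such a graph is convex with dividing set $\{y=0\}$.

Do this near every dividing curve, and cut along the resulting Legendrian link $\Lambda_0$. We obtain a convex surface isotopic to $F$ and bounded by $\Lambda_0$. Its negative region consists of $m$ half-discs on each boundary component.

A negative stabilization of the boundary adds one negative half-disc [EH]. Finally, $\Lambda$ and $\Lambda_0$ have a common negative stabilization, because their positive push-offs are transversely isotopic [EFM, EH]. ∎

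**Lemma 5.** *If a tiled surface $F$ is quasipositive, then $\Gamma_-$ consists of arcs that cut $F$ into discs.*

*Proof.* Each tile is cut by $\Gamma_-$ into collars of two opposite sides. Hence $F\setminus\Gamma_-$ deformation retracts onto the graph formed by the sides that miss $\Gamma_-$.

Suppose this graph contains an embedded cycle $c$, with surface framing $f$. The knot $c$ is $\xi_-$-Legendrian and misses the dividing set, so its contact framing is also $f$. Reflecting gives

$$\overline{tb}(c^*)\ge-f.$$

If $c$ bounds a disc in $F$, then $f=0$ and $c$ is unknotted. This contradicts $\overline{tb}(\text{unknot})=-1$. Otherwise (Q2) gives $\overline{tb}(c)\ge f$, which contradicts (Q3).

So the graph is a forest, and all the pieces are discs. A closed component of $\Gamma_-$ would bound discs on both sides. This is impossible, because $F$ has no closed component. ∎

*Proof of Theorem 3.* Let $\beta$ have $n$ strands.

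**Step 1: tile the surface.** By (G1), choose a grid link $R$ with $\beta(R)=\hat\beta$. Apply the first stabilization in (G2) until the conclusion of Lemma 4 holds for $R$ and for all its further negative stabilizations.

The two stabilizations in (G2) raise $m_+(K)$ and $m_-(K)$ independently. We may therefore also arrange that

$$m_+(K)=m_-(K)\ge1\quad\text{for every component }K.$$

The exchange class of $\beta(R)$ has not changed.

By (T1), we may now take $F$ to be a tiled surface bounded by $R$. Its $\xi_+$-negative region consists of $m_+(K)$ half-discs along each component $K$. By (Q1) and Lemma 5, $\Gamma_-$ is a system of arcs that cuts $F$ into discs.

**Step 2: move the half-discs.** Fix $K$ and put $m=m_\pm(K)$. Choose a collar $(\mathbb R/2m\mathbb Z)\times[0,2)$ of $K$ in which $\Gamma_-$ consists of the vertical lines over the integers. Number these lines so that the strips over the intervals $(2j,2j+1)$ are $\xi_-$-positive.

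For $j\in\mathbb Z/m$, let $D_j$ be a thin regular neighbourhood in $F$ of the polygonal path

$$(2j,0)\longrightarrow(2j+1,0)\longrightarrow(2j+2,1).$$

The $D_j$ are $m$ disjoint half-discs. Do this for every $K$, and let $\Gamma'_+$ be the union of their frontiers in $F$, with the $D_j$ declared negative. Then $\Gamma'_+$ is isotopic to $\Gamma_+$.

We list the components of $F\setminus(\Gamma'_+\cup\Gamma_-)$. Each $D_j$ is cut into four discs:

| Piece of $D_j$ | Sign for $\xi_-$ | Intersection with $\partial F$ |
|---|---|---|
| just left of the line over $2j$ | negative | one interval |
| between $2j$ and $2j+1$ | positive | one interval |
| between $2j+1$ and $2j+2$ | negative | one interval |
| the tip, just right of $2j+2$ | positive | empty |

Outside the half-discs there are two kinds of component. Below each slanted segment there is a disc that meets $\partial F$ in one interval. What remains of each component of $F\setminus\Gamma_-$ is a disc disjoint from $\partial F$.

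Every arc of $\Gamma_-$ ends inside the half-discs and leaves the collar, so it meets $\Gamma'_+$. Every arc of $\Gamma'_+$ meets $\Gamma_-$. Thus $(\Gamma'_+,\Gamma_-)$ is admissible. The table also shows that every region that is negative for both structures meets $\partial F$.

Apply (T2). We obtain a tiled surface $F'$ isotopic to $F$, whose boundary $R'$ differs from $R$ by commutations. By (G2), $\beta(R')$ is exchange equivalent to $\beta$. By (T0), every negative intersection point of $F'$ with the axis lies on $\partial F'$.

**Step 3: push the boundary off the axis.** Near a vertex of $R'$ on $A$, the surface $F'$ is a sector $\theta_1\le\theta\le\theta_2$ of a disc transverse to $A$.

At a positive vertex, $R'$ arrives along $\theta_2$ and leaves along $\theta_1$. The braid $\beta(R')$ runs from $\theta_2$ to $\theta_1+2\pi$. Passing to the braid therefore completes the sector to a small disc, which meets $A$ positively.

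At a negative vertex, $R'$ arrives along $\theta_1$ and leaves along $\theta_2$. The braid runs across the sector. Passing to the braid therefore cuts off the corner and removes the intersection point.

So $\beta(R')$ bounds a surface isotopic to $F$ that meets the axis only positively. This surface has maximal Euler characteristic, because $sl(\hat\beta)=-\chi(F)$. By (Q4), it is isotopic to the Bennequin surface of a band word exchange equivalent to $\beta$.

That word has $n-\chi(F)$ letters. Its exponent sum is $n+sl(\hat\beta)=n-\chi(F)$. Hence all its letters are positive. ∎

## 4. Proof of Theorem 1

By (Q1), we may assume that $F$ is a Legendrian ribbon. Let $b=b(\partial F)$. As in [Ha1], we first find a $b$-braid in the transverse class of $\partial F$.

Let $\beta_0$ be a braid in that transverse class, and let $\beta_1$ be any $b$-braid of the same link type. Choose grid links $R_0$ and $R_1$ for them. By (G3), there is a grid link $R$ with the $\xi_+$-type of $R_0$ and the $\xi_-$-type of $R_1$.

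Let $\beta(R)$ have $n$ strands and exponent sum $w$. By (G1), it is transversely isotopic to $\partial F$, so

$$w-n=-\chi(F).$$

Now apply (G1) after the reflection $\varphi\mapsto-\varphi$. The mirror images of $\beta(R)$ and $\hat\beta_1$ are transversely isotopic, so

$$w+n=w(\beta_1)+b.$$

Bennequin's inequality gives $w(\beta_1)-b\le-\chi(F)$. Therefore

$$2n=\chi(F)+w(\beta_1)+b\le2b,$$

and $n=b$. Theorem 3, applied to $\beta(R)$, completes the proof. ∎

## 5. Proof of Theorem 2

The permutation of $\beta_N$ is $(36)(35)(24)(14)(46)$. These five transpositions form a spanning tree on $\{1,\dots,6\}$, so their product is a 6-cycle. Thus $\hat\beta_N$ is a knot. Its exponent sum is $5p+5q+2=20N+7$, so

$$sl(\hat\beta_N)=20N+1.$$

We prove three lemmas. The first shows that $\hat\beta_N$ is sharp. The other two show that the exchange class of $\beta_N$ contains no SQP braid.

### 5.1 Sharpness

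**Lemma 6.** *The knot $\hat\beta_N$ bounds a Seifert surface of Euler characteristic $-20N-1$.*

*Proof.* We use the standard disc model of the band generators [BKL]. The punctures lie in clockwise order near the boundary of a round page, and $a_{ij}$ is the clockwise half twist along the chord $ij$. Words are read in time order.

The relation $a_{24}a_{26}=a_{26}a_{46}$ gives $a_{26}^{-1}a_{24}a_{26}=a_{46}$. The opposite conjugate $x$ is therefore the half twist along the arc from $4$ to $6$ that follows the chords $42$ and $26$ and passes around the far side of $2$.

We describe the surface by its intersections with the pages. Mark ten equally spaced points on the axis, in clockwise order:

$$u,\ 1,\ 2,\ 2',\ 3,\ v,\ 4,\ 5',\ 5,\ 6.$$

The points $u$ and $v$ will be negative intersections with the axis, and the other eight will be positive.

In a *state*, two disjoint chords join $u$ and $v$ to two of the positive points. The other six positive points are *occupied*: each is joined by a short radial arc to a puncture. All arcs are oriented away from the positive points. Each of the following moves is realized by an isotopy and one oriented saddle.

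* **Band.** Take two occupied points in the same complementary region of the two chords. Perform the half twist along the segment between their punctures.
* **Jump $j\to k$.** Suppose a chord joins a negative point $y$ to $k$, and $j$ is an occupied point in an adjacent region. Move the puncture from $j$ straight to $k$, and replace the chord $yk$ by $yj$. The saddle is between the chord and the dragged radial arc. The move takes place near the triangle $yjk$, which meets no other arc.
* **Switch.** If $u,j,v,k$ occur in this cyclic order, replace the chords $uj,vk$ by $uk,vj$.

Start with the chords $u2'$ and $v5'$, and perform the following moves.

| Move | Chords afterwards | Occupied points between the chords |
|---|---|---|
| $p$ bands on $36$, then $p$ on $35$ | $u2',\ v5'$ | $3,5,6$ |
| switch | $u5',\ v2'$ | $1,2,4$ |
| $p$ bands on $24$, then $p$ on $14$ | $u5',\ v2'$ | $1,2,4$ |
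| jump $2\to5'$ | $u2,\ v2'$ | $4,5',5,6$ |
| $p$ bands on $46$ | $u2,\ v2'$ | $4,5',5,6$ |
| jump $5\to2'$ | $u2,\ v5$ | $2',3,6$ |

Identify the final positions $2',5'$ with $2,5$ by sliding along the circle. The two jumps together give the clockwise half twist $a_{25}$. The half twist on $46$, conjugated back through the first jump, is $x$. So the braid traced out is the first bracket in (1).

The final state is the initial state rotated by $\pi$. Now perform the rotated sequence of moves, with $q$ in place of $p$. This returns to the initial state. The rotation adds $3$ to all indices modulo $6$, so the braid traced out is the second bracket in (1).

The arcs sweep out an embedded oriented surface bounded by $\hat\beta_N$. It has no closed component, since every positive point is occupied at some time. It meets the axis ten times and has $5p+5q+6=20N+11$ saddles. Its Euler characteristic is $10-(20N+11)=-20N-1$. ∎

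By Bennequin's inequality, $\hat\beta_N$ is sharp and has genus $10N+1$.

### 5.2 No positive conjugate

**Lemma 7.** *The braid $\beta_N$ is not conjugate to an SQP braid.*

*Proof.* Let $V\subset\mathbb Z[t^{\pm1}]^6$ be the submodule of vectors with coordinate sum zero. Reading indices cyclically, define for $i\ne j$

$$r_{ij}=e_i-e_j,\qquad \ell_{ij}(v)=v_i+\dots+v_{j-1},\qquad f_{ij}=\ell_{ij}-t\,\ell_{i+1,j+1},$$

$$T_{ij}(v)=v-f_{ij}(v)\,r_{ij}.$$

On $V$ we have $T_{ij}=T_{ji}$. Since $f_{ij}(r_{ij})=1+t$, we also have

$$T_{ij}^{\,k}(v)=v-\frac{1-(-t)^k}{1+t}\,f_{ij}(v)\,r_{ij}\qquad(k\in\mathbb Z).\tag{3}$$

The map $T_{i,i+1}$ sends $(v_i,v_{i+1})$ to $(tv_{i+1},\,v_i+(1-t)v_{i+1})$. So $\rho(\sigma_i)=T_{i,i+1}$ defines the reduced Burau representation.

For $i<j<k$, we have $f_{jk}(r_{ij})=-1$, $f_{ij}(r_{jk})=-t$, and $f_{ij}+f_{jk}=f_{ik}$. With (3), these give $T_{jk}T_{ij}T_{jk}^{-1}=T_{ik}$. Hence $\rho(a_{ij})=T_{ij}$ for all $i,j$. These maps involve no negative powers of $t$. Therefore every conjugate of an SQP braid has Burau trace in $\mathbb Z[t]$.

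We compute the lowest term of $\operatorname{tr}\rho(\beta_N)$. By (3), every positive power of $T_{ij}$ is congruent modulo $t$ to

$$P_{ij}(v)=v-\ell_{ij}(v)\,r_{ij}.$$

Next, $f_{24}(r_{26})=1$ and $f_{26}(r_{24})=t$. Substituting (3) into $\rho(x^p)=T_{26}T_{24}^pT_{26}^{-1}$ gives

$$t\,\rho(x^p)(v)\equiv\ell_{26}(v)\,r_{24}\pmod t.$$

Shifting all indices by $3$ gives $t\,\rho(x'^{\,q})(v)\equiv\ell_{53}(v)\,r_{51}$. The coefficient of $t^{-2}$ in $\operatorname{tr}\rho(\beta_N)$ is therefore

$$\ell_{53}\big(P_{25}P_{36}P_{35}P_{24}P_{14}\,r_{24}\big)\cdot\ell_{26}\big(P_{25}P_{36}P_{26}P_{15}P_{14}\,r_{51}\big).$$

The two factors are equal, by the same shift. For the first, we compute

$$\begin{aligned}
(0,1,0,-1,0,0)&\xrightarrow{P_{14}}(-1,1,0,0,0,0)\xrightarrow{P_{24}}(-1,0,0,1,0,0)\\
&\xrightarrow{P_{35}}(-1,0,-1,1,1,0)\xrightarrow{P_{36}}(-1,0,-2,1,1,1)\\
&\xrightarrow{P_{25}}(-1,1,-2,1,0,1).
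\end{aligned}$$

On the last vector, $\ell_{53}=v_5+v_6+v_1+v_2$ takes the value $1$. So the coefficient of $t^{-2}$ is $1$, and the trace is not in $\mathbb Z[t]$. ∎

### 5.3 No exchange move

Let $B_6$ act on isotopy classes of essential simple closed curves in the six-punctured disc. Two curves *cross* if their geometric intersection number $\iota$ is positive. For curves $\mu,\nu$ that cross $\gamma$, let $d_\gamma(\mu,\nu)$ be their annular projection distance. It is equivariant and satisfies the triangle inequality. There is a constant $C$ with the following properties [MM, Beh].

* **(M1)** If $\iota(\mu,\nu)\le2$, then $d_\gamma(\mu,\nu)\le C$.
* **(M2)** If $\gamma,\gamma',\mu$ cross pairwise, then $d_\gamma(\gamma',\mu)\le C$ or $d_{\gamma'}(\gamma,\mu)\le C$. This is Behrstock's inequality.
* **(M3)** For fixed $\mu$ and $\nu$, only finitely many $\gamma$ have $d_\gamma(\mu,\nu)>C$.
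* **(M4)** If $\tau$ is the Dehn twist about $\gamma$, then $d_\gamma(\mu,\tau^k\nu)\to\infty$ as $|k|\to\infty$.

**Lemma 8.** *For all sufficiently large $N$, no conjugate of $\beta_N$ has the form $P\sigma_5^{\pm1}Q\sigma_5^{\mp1}$ with $P,Q\in B_5$.*

*Proof.* Write $\beta=\beta_N$ and $h=a_{25}$.

**Step 1: a chain of twisting curves.** Rewrite (1) as

$$\beta=s_1^{n_1}\cdots s_{10}^{n_{10}}\,h^2,\qquad n_i\in\{p,q\}.$$

Here $s_1,\dots,s_5$ are $a_{36},a_{35},a_{24},a_{14},x$. The elements $s_6,\dots,s_{10}$ are $hyh^{-1}$ for $y=a_{36},a_{26},a_{15},a_{14},x'$. Extend to all $i\in\mathbb Z$ by $s_{i+10}=h^2s_ih^{-2}$ and $n_{i+10}=n_i$.

Each $s_i$ is a half twist inside a curve $c_i$ that encloses two punctures. These pairs of punctures repeat with period ten:

$$36,\ 35,\ 24,\ 14,\ 46,\ 36,\ 56,\ 12,\ 14,\ 13.\tag{4}$$

Consecutive curves $c_i$ cross. In eight of the ten cases, their pairs share exactly one puncture. The other two cases come from the crossing chords $35,24$ and from the images under $h$ of the crossing chords $26,15$. Note also that any five cyclically consecutive pairs in (4) contain all six punctures.

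Define $g_i$ for $i\in\mathbb Z$ by $g_0=1$ and $g_i=g_{i-1}s_i^{n_i}$. Put $\gamma_i=g_{i-1}c_i=g_ic_i$ and $d_i=d_{\gamma_i}$. Consecutive curves $\gamma_i$ cross. Since $g_{i+10}=\beta g_ih^{-2}$, we have

$$\gamma_{i+10}=\beta\gamma_i.$$

Any five consecutive $\gamma_i$ together enclose all six punctures. This follows from the same property of (4), because $s_i$ fixes each puncture outside $c_i$.

Finally, $d_i(\gamma_{i-1},\gamma_{i+1})=d_{c_i}(c_{i-1},s_i^{n_i}c_{i+1})$, and $s_i^2$ is a Dehn twist about $c_i$. By (M4) and periodicity, for large $N$ we have

$$d_i(\gamma_{i-1},\gamma_{i+1})>3C\quad\text{for all }i.\tag{5}$$

**Step 2: positions along the chain.** Suppose a curve $\mu$ crosses $\gamma_i$. Say that $\mu$ is *before* $i$ if $d_i(\mu,\gamma_{i-1})\le C$, and *after* $i$ if $d_i(\mu,\gamma_{i+1})\le C$. A curve that misses $\gamma_i$ is neither. We record five facts.

(a) *If $\iota(\mu,\nu)\le2$, it is impossible that $\mu$ is before $i$ and $\nu$ is after $i$.* This follows from (M1) and (5), and includes the case $\mu=\nu$.

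(b) *If $\mu$ is not after $i$ and crosses $\gamma_{i+1}$, then $\mu$ is before $i+1$.* Use (M1) if $\mu$ misses $\gamma_i$, and (M2) otherwise. Symmetrically, if $\mu$ is not before $i+1$ and crosses $\gamma_i$, then it is after $i$.

(c) *If $\mu$ is before $i$, then it is before every larger index.* By (a), it is not after $i$. It therefore crosses $\gamma_{i+1}$ by (M1), and (b) applies. Symmetrically, if $\mu$ is after $i$, then it is after every smaller index.

(d) *No curve is before every index, and no curve is after every index.* The curve $\gamma_j$ is after $j-1$, hence after every $i<j$. In particular, the $\gamma_i$ are distinct. If $\mu$ were before every index, then (5) would give $d_i(\mu,\gamma_0)>C$ for all $i<0$, contradicting (M3). The other case is symmetric.

(e) *Let $J(\mu)$ be the set of indices that $\mu$ is neither before nor after. If $\mu$ encloses five punctures, then $|J(\mu)|\le4$.* By (c), $J(\mu)$ is an interval. If it has at least two elements, then (b) shows that $\mu$ misses $\gamma_i$ for every $i\in J(\mu)$. These curves then lie inside $\mu$, so none of them encloses the sixth puncture. By Step 1, there are at most four of them.

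**Step 3: excluding an exchange move.** Suppose a conjugate of $\beta$ equals $PQ'$, where $Q'=\sigma_5^{\pm1}Q\sigma_5^{\mp1}$ and $P,Q\in B_5$. Let $\mu$ be the standard curve around the first five punctures, and let $\nu=\sigma_5^{\pm1}\mu$. Then $P$ fixes $\mu$ and $Q'$ fixes $\nu$. Hence

$$\iota(\nu,\mu)=2=\iota(\mu,PQ'\nu).$$

Conjugating back and iterating, we obtain curves $\mu_k$ for $k\in\mathbb Z$. Each encloses five punctures, and

$$\iota(\mu_k,\mu_{k+1})=2,\qquad \mu_{k+2}=\beta\mu_k.$$

We have $J(\mu_{k+2})=J(\mu_k)+10$. By (e), the sets $J(\mu_k)$ together meet at most eight residue classes modulo $10$. Choose an index $i$ that lies in none of them.

Every $\mu_k$ is then before or after $i$. By (a), the same alternative holds for all $k$. Suppose they are all before $i$; the other case is symmetric. Since $\mu_{2k}=\beta^k\mu_0$, the curve $\mu_0$ is before $i-10k$ for every $k$. By (c), it is before every index. This contradicts (d). ∎

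*Proof of Theorem 2.* Sharpness and the genus follow from Lemma 6. For large $N$, Lemma 8 shows that the exchange class of $\beta_N$ is its conjugacy class. By Lemma 7, this class contains no SQP braid. By Theorem 3, $\hat\beta_N$ is not transversely isotopic to the boundary of a Legendrian ribbon. By (Q1), it is not transversely isotopic to the closure of an SQP braid. ∎

**Remark.** The braids $\beta_N$ are products of conjugates of the $\sigma_i$, so they are quasipositive. They do not bear on the four-dimensional question of whether sharpness of the slice-Bennequin inequality implies quasipositivity.
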